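\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\m}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\NN}{\mathbb N}
\newcommand{\CC}{\mathbb C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\len}{\lambda}

\title{Multiplicities and a converse to the Brian\c con--Skoda theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

The Brian\c con--Skoda theorem bounds the power to which the integral closure of an ideal must be raised before it falls inside the ideal. Its history is told in \cite[Chapter 13]{SH} and \cite{MMRS}, so we recall only the statement. Local rings are Noetherian throughout. We write $\overline I$ for integral closure, $e(I)$ for multiplicity, and $\len$ for length.

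\begin{theorem}\label{BS}
Let $R$ be an F-rational or pseudo-rational local ring, and let $I$ be an ideal with $\ell$ generators. Then $\overline{I^{\ell+w}}\subseteq I^{w+1}$ for every $w\ge0$.
\end{theorem}

For regular rings this is due to Brian\c con and Skoda \cite{BS} and to Lipman and Sathaye \cite{LS}. Aberbach and Huneke proved it for F-rational rings \cite{AH}. The pseudo-rational case was begun by Lipman and Teissier \cite{LT} and completed by Ma, McDonald, R.G.\ and Schwede \cite{MMRS}.

This paper is about the opposite question. Let $J$ be a parameter ideal of $(R,\m)$, that is, an ideal generated by a full system of parameters, and let $\fa$ be any $\m$-primary ideal. How high must a power of $\fa$ be if it lies in $J$? In characteristic $p$ the question has an asymptotic form.

\begin{definition}[\cite{HMTW}]
Let $R$ have characteristic $p>0$, and let $\fa$ and $K$ be $\m$-primary. For $q=p^e$ let $\nu(q)$ be the largest $n$ with $\fa^n\not\subseteq K^{[q]}$. The \emph{F-threshold} of $\fa$ with respect to $K$ is $c^K(\fa)=\liminf_q\nu(q)/q$. (The limit exists, by \cite{DNP}.)
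\end{definition}

Huneke, Musta\c t\u a, Takagi and Watanabe proposed the following answer in 2008.

\begin{conjecture}[{\cite[Conjecture 5.1]{HMTW}}]\label{conj}
Let $(R,\m)$ be a local ring of characteristic $p>0$ and dimension $d\geq 1$. If $J$ is a parameter ideal and $\fa$ is $\m$-primary, then
\[
e(\fa)\ \ge\ \Big(\frac d{c^J(\fa)}\Big)^d e(J).
\]
\end{conjecture}

When $R$ is regular and $J=\m$, this is the characteristic $p$ form \cite{TW} of the inequality of de Fernex, Ein and Musta\c t\u a for log canonical thresholds \cite{dFEM}. The conjecture was also known in dimension one, for ideals $J$ generated by powers of a regular system of parameters \cite{HMTW}, and for homogeneous systems of parameters in graded rings \cite{HMTW,HTW}. Meng and Mukhopadhyay gave an equivalent formulation \cite{MM}. As far as we know, it has remained open even for regular $R$.

For smooth complex varieties and $J=\m$, a sharper inequality is available. Write $e_i=e_i(\fa,J)$ for the mixed multiplicity of $i$ copies of $\fa$ and $d-i$ copies of $J$, so that $e_0=e(J)$ and $e_d=e(\fa)$. Put
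\[
\sigma(\fa,J)=\frac{e_0}{e_1}+\frac{e_1}{e_2}+\dots+\frac{e_{d-1}}{e_d}.
\]
The inequality of arithmetic and geometric means gives
\begin{equation}\label{amgm}
\sigma(\fa,J)\ \ge\ d\,\big(e(J)/e(\fa)\big)^{1/d}.\tag{$*$}
\end{equation}

\begin{theorem}[Demailly and Pham \cite{DP}]\label{DP}
If $\fa$ is an $\m$-primary ideal of $\CC[[x_1,\dots,x_d]]$, then $\lct(\fa)\ge\sigma(\fa,\m)$.
\end{theorem}

Baily has extended this to F-thresholds with respect to $\m$ in regular rings \cite{Ba}.

We will prove Conjecture \ref{conj}, and we will prove it in the sharper form of Theorem \ref{DP}. In every local ring of characteristic $p$,
\[
c^{J^{w+1}}(\fa)\ \ge\ \sigma(\fa,J)+w\,\frac{e_0}{e_1}\qquad\text{for all }w\ge0
\]
(Theorem \ref{charp}). We also determine when equality holds in the conjecture. The method works in mixed characteristic, and it leads to a converse of Theorem \ref{BS} with no hypothesis on the local ring:
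\[
\fa^{N+1}\subseteq J^{w+1}\quad\Longrightarrow\quad N+d\ \ge\ \sigma(\fa,J)+w\,\frac{e_0}{e_1}
\]
(Theorem \ref{all}). In particular, $\fa^{N+1}\subseteq J$ forces $e(J)\le(1+N/d)^d\,e(\fa)$, an inequality discussed in \cite[\S5]{HMTW}.

Two further conjectures follow. Combining Theorem \ref{BS} with its converse, we show in Section 4 that an F-rational or pseudo-rational complete intersection of dimension $d$ has multiplicity at most $2^{d-1}$. This is Watanabe's conjecture for rational singularities. In Section 5 we show that equality holds in Theorem \ref{DP} exactly when $\fa$ has the integral closure of an ideal generated by powers of coordinates, as Bivi\`a-Ausina conjectured.

The plan of the proof is to cut the powers of $\fa$ into slices, each of which is an ideal on the curve defined by $d-1$ generators of $J$. Each branch of the curve then gives a convex set. Convex sets of this kind come from the theory of Newton--Okounkov bodies \cite{LM,KK,Cu}, and the use of a hyperplane separating such a set from a cube is the argument of \cite{dFEM}. The difficulty for general $J$ is that colengths are not controlled by convex sets when nilpotents are present. We remove the nilpotents by taking generic generators of $J$, in the sense of Rees \cite{Re}, which makes the curve generically reduced. Colon capturing in $R^+$ then takes the place of degeneration to a monomial ideal. The next section collects what we need about $R^+$ and about mixed multiplicities.

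\section{Plus Closure and Mixed Multiplicities}

\begin{definition}
The \emph{absolute integral closure} $R^+$ of a domain $R$ is its integral closure in an algebraic closure of its fraction field.
\end{definition}

Every homomorphism of domains $R\to D$ extends to a homomorphism $R^+\to D^+$. We write $f^{1/m}$ for any $m$th root of $f$. Two choices differ by a unit, so membership in an ideal does not depend on the choice.

\begin{theorem}\label{plus}
Let $R$ be a complete local domain of dimension $d\geq 1$ and residue characteristic $p>0$. Let $S\subseteq R^+$ be a module-finite extension of $R$.
\begin{enumerate}
\item If $x_1,\dots,x_d$ is a system of parameters of $S$ and $0\le u<m$, then
\[
(x_1,\dots,x_{d-1},x_d^m)R^+:x_d^u=(x_1,\dots,x_{d-1},x_d^{m-u})R^+.
\]
\item If $I\subseteq S$ is primary to the maximal ideal and has $r$ generators, then $\overline{I^{r+k}}\subseteq I^{k+1}R^+$ for all $k\ge0$.
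\end{enumerate}
\end{theorem}

Both statements are usually made for the $p$-adic completion of $R^+$. The completion may be dropped here because every ideal involved contains a power of $p$. Part (1) holds because the completion is a balanced big Cohen--Macaulay algebra, by Hochster and Huneke in characteristic $p$ \cite{HH1} and by Bhatt in mixed characteristic \cite{Bh}. For part (2) see \cite[Theorem 7.1]{HH2} and \cite[Corollary C]{MMRS}.

The following invariant is a version of the BCM-threshold of Rodr\'iguez-Villalobos and Schwede \cite{RVS}.

\begin{definition}
Let $(R,\m)$ be a complete local domain of residue characteristic $p>0$, and let $\fa$ and $K$ be $\m$-primary. Define $c_+^K(\fa)$ to be the infimum of the numbers $t>0$ such that
\[
f^{1/m}\in KR^+\quad\text{whenever } f\in\fa^n,\ m\geq 1\text{ and } n\ge tm .
\]
For an arbitrary local ring $R$ of residue characteristic $p$, define $c^K_+(\fa)$ to be the maximum of $c_+^{KD}(\fa D)$ over the domains $D=\widehat R/\fp$ with $\dim D=\dim R$.
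\end{definition}

\begin{lemma}\label{compare}
Let $(R,\m)$ be a local ring of dimension $d\ge1$ and residue characteristic $p>0$, and let $\fa$ and $K$ be $\m$-primary.
\begin{enumerate}
\item If $R$ has characteristic $p$, then $c_+^K(\fa)\le c^K(\fa)$.
\item If $\fa$ has a reduction with $d$ generators and $\fa^{N+1}\subseteq K$, then $c_+^K(\fa)\le N+d$.
\item If $R\subseteq D$ is a local inclusion of complete local domains and $\m D$ is primary to the maximal ideal, then $c_+^{KD}(\fa D)\le c_+^K(\fa)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Containments of ideals pass to quotients of $\widehat R$, so we may take $R$ to be a complete domain. Write $\fa=(y_1,\dots,y_r)$. Integral closures below are taken in a module-finite extension containing the roots that appear.

(1) Suppose $\fa^{n_0}\subseteq K^{[q]}$. Let $f\in\fa^n$ with $n/m\ge(n_0+r-1)/q$, and put $z=f^{1/m}$. Then $z^q\in\overline{\fa^{n_0+r-1}}$, so Theorem \ref{plus}(2) gives $z^q\in K^{[q]}R^+$. Taking $q$th roots, we find $z\in KR^+$. Hence $c_+^K(\fa)\le(\nu(q)+r)/q$ for every $q$.

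(2) Let $\fq$ be the reduction. If $f\in\fa^n$ and $n\ge(N+d)m$, then $f^{1/m}\in\overline{\fq^{N+d}}\subseteq\fq^{N+1}R^+\subseteq KR^+$.

(3) Let $f\in\fa^nD$ with $n/m>c_+^K(\fa)$. For a large integer $k$, let $\fb$ be generated by the elements $y_i^{1/(mk)}$. Then
\[
f^{1/m}\in\overline{\fb^{kn}}\subseteq\fb^{kn-r+1}D^+.
\]
The ideal $\fb^{kn-r+1}$ is generated by $(mk)$th roots of elements of $\fa^{kn-r+1}$. Since $(kn-r+1)/(mk)>c_+^K(\fa)$ for large $k$, these roots lie in $KR^+$. Thus $f^{1/m}\in KD^+$.
\end{proof}

The mixed multiplicities of two $\m$-primary ideals are the positive integers defined by
\[
e(\fa^rJ^s)=\sum_{i=0}^d\binom di e_i\,r^is^{d-i}.
\]
They do not change under completion, or under passage to $R(T)=R[T]_{\m[T]}$ for a finite set of variables $T$. We use the following facts, for which \cite[Chapter 17]{SH} is a general reference.

\begin{theorem}\label{mixed}
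Let $(R,\m)$ be a local ring of dimension $d\ge1$, and put $\rho_i=e_i/e_{i-1}$.
\begin{enumerate}
\item $e_i(\fa,J)=\sum_\fp\len(R_\fp)\,e_i(\fa R/\fp,JR/\fp)$, summed over the primes with $\dim R/\fp=d$.
\item If $d\ge2$ and $x\in J$ is superficial for $J,\fa$ and lies in no minimal prime, then $e_0,\dots,e_{d-1}$ are unchanged on passing to $R/xR$.
\item \textup{(Teissier; Rees and Sharp \cite{RS})} $\rho_1\le\rho_2\le\dots\le\rho_d$.
\item \textup{(Teissier; Rees and Sharp; Katz \cite{Ka})} If $R$ is formally equidimensional, $d\ge2$, and every $\rho_i$ equals $s/r$, then $\overline{\fa^r}=\overline{J^s}$.
\end{enumerate}
\end{theorem}

\section{Thresholds and Multiplicities}

We begin with the construction on which everything else rests. Let $(R,\m)$ be a complete local ring of dimension $d\ge1$, let $x_1,\dots,x_d$ be a system of parameters, and let $\fa$ be $\m$-primary. Put
\[
R_j=R/(x_{j+1},\dots,x_d),\qquad 1\le j\le d.
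\]
Given $n\ge1$ and $u=(u_2,\dots,u_d)\in\NN^{d-1}$, define ideals $L_j\subseteq R_j$ by
\[
L_d=\fa^n,\qquad L_{j-1}=\big(L_j:_{R_j}x_j^{u_j}\big)R_{j-1}.
\]
We call $I_n(u)=L_1$ a \emph{slice} of $\fa^n$. It is an ideal of the one-dimensional ring $R_1$. Explicitly, $g\in I_n(u)$ if and only if there are $g_2,\dots,g_{d+1}\in R$ such that $g_2$ lifts $g$ and
\begin{equation}\label{chain}
g_{d+1}\in\fa^n,\qquad x_j^{u_j}g_j\equiv g_{j+1}\ \bmod (x_{j+1},\dots,x_d)\quad(2\le j\le d).\tag{A}
\end{equation}
Multiplying two such chains shows that
\begin{equation}\label{mult}
I_n(u)\,I_{n'}(u')\subseteq I_{n+n'}(u+u').\tag{B}
\end{equation}

Let $L$ be an ideal of finite colength in a local ring $S$, and let $x$ be a nonunit. The filtration by the ideals $x^kS+L$ gives $\len(S/L)=\sum_{k\ge0}\len\big(S/((L:x^k)+xS)\big)$. Applying this repeatedly, we obtain
\begin{equation}\label{length}
\len(R_j/\fa^nR_j)=\sum_{u_2,\dots,u_j\ge0}\len\big(R_1/I_n(u_2,\dots,u_j,0,\dots,0)\big).\tag{C}
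\end{equation}

For each minimal prime $P$ of $R_1$, the normalization $V_P$ of $R_1/P$ is a discrete valuation ring, finite over $R_1$. Let $v_P$ be its valuation, scaled so that $v_P(x_1)=1$, and put $m_P=\len_{R}(V_P/x_1V_P)$. If $R_1$ is generically reduced, then $\sum_Pm_P=e(x_1R_1)$. Finally, put
\[
\Gamma_P=\Big\{\tfrac1n\big(v_P(g),u_2,\dots,u_d\big)\ :\ n\ge1,\ u\in\NN^{d-1},\ g\in I_n(u),\ g\notin P\Big\}\subseteq\mathbb R^d_{\ge0}.
\]

\begin{proposition}\label{count}
Let $t>0$, and suppose that no point of any $\Gamma_P$ has all its coordinates less than $1/t$. Then there are positive real numbers $a_{P,1},\dots,a_{P,d}$ such that
\begin{enumerate}
\item $\sum_i1/a_{P,i}\le t$ for each $P$;
\item $\sum_i\gamma_i/a_{P,i}\ge1$ for all $\gamma\in\Gamma_P$;
\item $e(\fa R_j)\ge\sum_Pm_P\,a_{P,1}\cdots a_{P,j}$ for $1\le j\le d$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $k$ with $x_i^k\in\fa$ for all $i$, and fix $P$. By \eqref{mult}, the set $\Gamma_P$ is closed under convex combinations with rational coefficients. Its convex hull is therefore disjoint from the open convex set $O=(-\infty,1/t)^d$. Hence there are a nonzero linear form $\sum b_i\gamma_i$ and a number $\beta$ such that the form is at most $\beta$ on $O$ and at least $\beta$ on $\Gamma_P$.

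The bound on $O$ gives $b_i\ge0$ and $\sum b_i\le t\beta$. Thus $\beta>0$, and we may take $\beta=1$. Since $x_i^k\in\fa$, the set $\Gamma_P$ contains $k$ times the $i$th unit vector, so $b_i>0$. Setting $a_{P,i}=1/b_i$ proves (1) and (2).

To prove (3), let $\delta$ be the length of the cokernel of $R_1\to V=\prod_PV_P$. For every ideal $L$ of finite colength in $R_1$, the map $R_1/L\to V/LV$ has cokernel of length at most $\delta$. Consequently
\[
\len(R_1/L)\ \ge\ \sum_Pm_P\,v_P(L)-\delta .
\]
The term $\delta$ may be omitted when $L=R_1$.

Now fix $j$, and consider the vectors $u$ occurring in \eqref{length}. If some $u_i\ge kn$, then $I_n(u)=R_1$. So at most $(kn)^{j-1}$ of these slices are proper ideals. By (2),
\[
v_P(I_n(u))\ \ge\ \phi_P(u):=a_{P,1}\max\Big(0,\ n-\sum_{i=2}^j\frac{u_i}{a_{P,i}}\Big).
\]
The function $\phi_P$ is nonincreasing in each variable. Its sum over $\NN^{j-1}$ is therefore at least its integral over $\mathbb R_{\ge0}^{j-1}$, which is $a_{P,1}\cdots a_{P,j}\,n^j/j!$. Substituting in \eqref{length} gives
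\[
\len(R_j/\fa^nR_j)\ \ge\ \frac{n^j}{j!}\sum_Pm_P\,a_{P,1}\cdots a_{P,j}-\delta(kn)^{j-1}.
\]
Since $\dim R_j=j$, letting $n$ tend to infinity proves (3).
\end{proof}

The next lemma turns a small point of $\Gamma_P$ into an element outside the plus closure of the parameters.

\begin{lemma}\label{roots}
Suppose that $R$ is equidimensional and has residue characteristic $p>0$. Let $g\in I_n(u)$, let $P$ be a minimal prime of $R_1$, and let $m$ be an integer larger than each of $v_P(g),u_2,\dots,u_d$. Then there are an element $f\in\fa^n$ and a minimal prime $\fp$ of $R$ such that
\[
f^{1/m}\notin(x_1,\dots,x_d)(R/\fp)^+.
\]
\end{lemma}

\begin{proof}
Choose $g_2,\dots,g_{d+1}$ as in \eqref{chain}, and put $f=g_{d+1}$. Let $\fp_1$ be the preimage of $P$ in $R$. For $j\ge2$, choose a minimal prime $\fp_j$ of $(x_{j+1},\dots,x_d)$ inside $\fp_{j-1}$. As $R$ is equidimensional and catenary, $D_j=R/\fp_j$ has dimension $j$, with system of parameters $x_1,\dots,x_j$. We take $\fp=\fp_d$.

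Assume that the conclusion is false. We show by descending induction on $j$ that
\[
g_{j+1}^{1/m}\in(x_1,\dots,x_j)D_j^+ .
\]
For $j=d$ this is the assumption. Suppose that it holds for some $j\ge2$, and put $\xi=x_j^{1/m}\in D_j^+$. We have $g_{j+1}=x_j^{u_j}g_j$ in $D_j$, so
\[
\xi^{u_j}g_j^{1/m}\in(x_1,\dots,x_{j-1},\xi^m)D_j^+ .
\]
Since $u_j<m$, Theorem \ref{plus}(1) gives $g_j^{1/m}\in(x_1,\dots,x_{j-1},\xi)D_j^+$. The map $D_j^+\to D_{j-1}^+$ kills $x_j$, and hence kills $\xi$. This completes the induction.

For $j=1$ we conclude that $g/x_1^m$ is integral over $D_1$. Thus $v_P(g)\ge m$, contrary to the choice of $m$.
\end{proof}

Proposition \ref{count} is useful only when $\sum m_P$ accounts for the whole multiplicity of the parameters. Generic generators ensure this.

\begin{lemma}\label{generic}
Let $D$ be a complete local domain of dimension $d\ge1$, let $J=(y_1,\dots,y_d)$ be a parameter ideal, and let $\fa$ be primary to the maximal ideal. Let $R$ be the completion of $D(T)$, where $T=(T_{ik})$ is a $d\times d$ matrix of variables, and put $x_i=\sum_kT_{ik}y_k$. Then
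\begin{enumerate}
\item $R$ is equidimensional and $JR=(x_1,\dots,x_d)$;
\item $R_1$ is generically reduced;
\item $e(x_1R_1)=e_0(\fa,J)$, and $e(\fa R_j)=e_j(\fa,J)$ for $1\le j\le d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because $D(T)$ is an excellent domain in which $\det T$ is a unit.

Let $C=D(T)/(x_2,\dots,x_d)$. A nonmaximal prime of $C$ fails to contain some $y_k$. Once $y_k$ is inverted, the equation $x_i=0$ can be solved for $T_{ik}$. Hence $C$ is, at that prime, a localization of a polynomial ring over $D[1/y_k]$. So $C$ is reduced on its punctured spectrum. Since $C$ is excellent, the same is true of $R_1=\widehat C$. This proves (2).

For (3) we use that a generic element of $J$ is superficial for $J,\fa$ and lies in no minimal prime; compare \cite{Re}. Indeed, the usual construction of a superficial element requires its leading form to avoid those associated primes of certain graded modules which do not contain all the leading forms of the $y_k$. After variables are adjoined, these primes are extended from the original ring, and an extended prime contains $\sum_kT_{ik}y_k$ only if it contains every $y_k$.

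Adjoin the rows of $T$ one at a time, beginning with the last. Each $x_j$ is then a generic element of $J$ over the ring obtained by killing $x_{j+1},\dots,x_d$. By Theorem \ref{mixed}(2), the mixed multiplicities of $\fa R_j$ and $JR_j$ are $e_0,\dots,e_j$. This gives (3).
\end{proof}

We also need an elementary inequality. When there is only one index $P$, it amounts to the monotonicity used in \cite{DP}.

\begin{lemma}\label{numerical}
Let $m_P$ and $a_{P,i}$ be positive real numbers, where $P$ runs over a finite set and $1\le i\le d$. Suppose that $\sum_i1/a_{P,i}\le t$ for each $P$. Let $0<\rho_1\le\dots\le\rho_d$ satisfy
\[
\rho_1\cdots\rho_j\sum_Pm_P\ \ge\ \sum_Pm_P\,a_{P,1}\cdots a_{P,j}\qquad(1\le j\le d).
\]
Then $\sum_i1/\rho_i\le t$. If equality holds, then $a_{P,i}=\rho_i$ for all $P$ and $i$.
\end{lemma}

\begin{proof}
We may assume that $\sum m_P=1$. Put $\theta_i=\sum_Pm_P\log(\rho_i/a_{P,i})$. The hypothesis and the concavity of the logarithm give $\theta_1+\dots+\theta_j\ge0$ for every $j$. Since the numbers $1/\rho_i$ are positive and nonincreasing, summation by parts gives $\sum_i\theta_i/\rho_i\ge0$.

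Now apply $y\ge1+\log y$ to $y=\rho_i/a_{P,i}$. We obtain
\[
t\ \ge\ \sum_{i,P}\frac{m_P}{a_{P,i}}\ \ge\ \sum_i\frac{1+\theta_i}{\rho_i}\ \ge\ \sum_i\frac1{\rho_i}.
\]
The middle inequality is strict unless every $y$ equals $1$.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{main}
Let $(R,\m)$ be a local ring of dimension $d\ge1$ and residue characteristic $p>0$. Let $J$ be a parameter ideal and let $\fa$ be $\m$-primary. Then for every $w\ge0$,
\[
c_+^{J^{w+1}}(\fa)\ \ge\ \sigma(\fa,J)+w\,\frac{e_0}{e_1}.
\]
\end{theorem}

\begin{proof}
Fix $t>c_+^{J^{w+1}}(\fa)$. Let $D$ be one of the $d$-dimensional domains $\widehat R/\fp$. Let $R'$ and $x_1,\dots,x_d$ be the ring and the parameters which Lemma \ref{generic} attaches to $D$. We carry out the construction of this section in $R'$, using the system of parameters
\[
x_1^{w+1},\ x_2,\ \dots,\ x_d .
\]
The ideal generated by these elements contains $J^{w+1}R'$.

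We claim that the hypothesis of Proposition \ref{count} holds. If not, there are $P$ and $g\in I_n(u)$ such that $v_P(g),u_2,\dots,u_d$ are all less than $n/t$. By \eqref{mult} we may replace $(g,n,u)$ with $(g^k,kn,ku)$. So we may assume that some integer $m\le n/t$ exceeds all these numbers. Lemma \ref{roots} then gives an element $f\in\fa^nR'$ and a quotient $D'$ of $R'$ by a minimal prime such that
\[
f^{1/m}\notin J^{w+1}(D')^+ .
\]
On the other hand, $D\to D'$ is injective because $R'$ is flat over $D$. By Lemma \ref{compare}(3), the threshold of $\fa D'$ with respect to $J^{w+1}D'$ is less than $t$. As $n\ge tm$, this is a contradiction, and the claim follows.

Proposition \ref{count} and Lemma \ref{generic} now provide positive numbers $m_P$ and $a_{P,i}$ such that
\[
\sum_i\frac1{a_{P,i}}\le t,\qquad \sum_Pm_P=(w+1)e_0,\qquad \sum_Pm_P\,a_{P,1}\cdots a_{P,j}\le e_j\quad(1\le j\le d).
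\]
Here the $e_j$ are computed in $D$. Multiply the $m_P$ by $\len(\widehat R_\fp)$, and combine the families coming from all the domains $D$. By Theorem \ref{mixed}(1), the same relations then hold with the $e_j$ computed in $R$.

By Theorem \ref{mixed}(3), the sequence
\[
\frac{e_1}{(w+1)e_0},\quad\frac{e_2}{e_1},\quad\dots,\quad\frac{e_d}{e_{d-1}}
\]
is nondecreasing. Lemma \ref{numerical} applies to it and gives $\sigma(\fa,J)+we_0/e_1\le t$.
\end{proof}

Conjecture \ref{conj} is a direct consequence.

\begin{theorem}\label{charp}
Let $(R,\m)$ be a local ring of characteristic $p>0$ and dimension $d\ge1$. Let $J$ be a parameter ideal and let $\fa$ be $\m$-primary. Then
\[
c^{J^{w+1}}(\fa)\ \ge\ \sigma(\fa,J)+w\,\frac{e_0}{e_1}\quad(w\ge0),\qquad\text{and}\qquad e(\fa)\ \ge\ \Big(\frac d{c^J(\fa)}\Big)^de(J).
\]
If $R$ is formally equidimensional and $d\ge2$, then the second inequality is an equality if and only if $\overline{\fa^r}=\overline{J^s}$ for some positive integers $r$ and $s$.
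\end{theorem}

\begin{proof}
The first inequality follows from Theorem \ref{main} and Lemma \ref{compare}(1). The second follows from the case $w=0$ and \eqref{amgm}.

If the second inequality is an equality, then so is \eqref{amgm}. All the ratios $e_i/e_{i-1}$ then agree, and Theorem \ref{mixed}(4) applies.

Conversely, suppose $\overline{\fa^r}=\overline{J^s}$. Then $e(\fa)=(s/r)^de(J)$, and there is an integer $n_0$ with $\fa^{r(n+n_0)}\subseteq J^{sn}$ for all $n$. Since $J^{dq}\subseteq J^{[q]}$, we get $c^J(\fa)\le dr/s$. This is the reverse inequality.
\end{proof}

For ordinary containments, the restriction on the characteristic can be removed.

\begin{theorem}\label{all}
Let $(R,\m)$ be any local ring of dimension $d\ge1$. Let $J$ be a parameter ideal and let $\fa$ be $\m$-primary. If $\fa^{N+1}\subseteq J^{w+1}$ for integers $N,w\geq 0$, then
\[
N+d\ \ge\ \sigma(\fa,J)+w\,\frac{e_0}{e_1}.
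\]
In particular, if $\fa^{N+1}\subseteq J$, then $e(J)\le(1+N/d)^d\,e(\fa)$.
\end{theorem}

\begin{proof}
The last statement follows from the first and \eqref{amgm}. After passing to $R(T)$ we may assume that the residue field is infinite, so that every $\m$-primary ideal has a reduction with $d$ generators. If the residue characteristic is positive, the result follows from Theorem \ref{main} and Lemma \ref{compare}(2).

Suppose that $R$ contains $\mathbb Q$. By Aschenbrenner and Schoutens \cite[\S\S4--5]{AS}, there is a faithfully flat map $R\to R_\infty$ with the following properties: $R_\infty$ is an ultraproduct of complete local rings $R_\alpha$ of prime characteristic and dimension $d$, and $\m R_\infty$ is its maximal ideal. For an ideal $\fb$ of $R$, let $\fb_\alpha$ be generated by the $\alpha$-components of a fixed set of generators of $\fb$. Any containment between products of such ideals which holds in $R$ also holds in almost all $R_\alpha$.

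We check that $e(\fb_\alpha)=e(\fb)$ for almost all $\alpha$ when $\fb$ is $\m$-primary. Let $z=z_1,\dots,z_d$ generate a reduction of $\fb$. Then $z_\alpha$ generates a reduction of $\fb_\alpha$ for almost all $\alpha$. The ultraproduct of the Koszul homology modules $H_i(z_\alpha;R_\alpha)$ is $H_i(z;R)\otimes_RR_\infty$, which has the same finite length as $H_i(z;R)$. So the Euler characteristics of the Koszul complexes agree for almost all $\alpha$, and these are the multiplicities.

The numbers $e(\fa^rJ)$ for $0\le r\le d$ determine all the $e_i(\fa,J)$. Hence, for almost all $\alpha$, the pair $\fa_\alpha,J_\alpha$ satisfies the hypotheses and has the same mixed multiplicities as $\fa,J$. The characteristic $p$ case finishes the proof.
\end{proof}

\begin{remark}
The bound is attained in a regular ring by $\fa=\m$ and $J=(x_1^{b_1},\dots,x_d^{b_d})$. There $\sigma(\fa,J)=\sum b_i$ and $e_0/e_1=\max b_i$.

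Theorem \ref{all} also contains the monomial theorem, which explains the need for a result as deep as Theorem \ref{plus}(1). Indeed, let $\fa=(x_1,\dots,x_d)$ be a parameter ideal and put $J=(x_1^{k+1},\dots,x_d^{k+1})$. If $(x_1\cdots x_d)^k\in J$, then $\fa^{dk}\subseteq J$. This is impossible because $\sigma(\fa,J)=d(k+1)$.
\end{remark}

\section{Complete Intersections}

Watanabe showed that a $d$-dimensional abelian quotient singularity which is a complete intersection has multiplicity at most $2^{d-1}$ \cite{Wa}. He conjectured that the same bound holds for every complete intersection with rational singularities. Shibata proved this for $d\le32$ and proposed a refinement involving the log canonical threshold \cite{Sh}. Huneke and Watanabe \cite{HW} used the Brian\c con--Skoda theorem to bound the multiplicities of F-rational rings in general. We follow their reduction to an Artinian ring, and then apply the next theorem. For graded algebras it is just the inequality of arithmetic and geometric means.

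\begin{theorem}\label{artin}
Let $(A,\m)$ be an Artinian complete intersection of embedding dimension $c\ge1$, and suppose that $\m^{N+1}=0$. Then $c\le N$ and
\[
\len(A)\ \le\ \Big(1+\frac Nc\Big)^c\ \le\ 2^N .
\]
Moreover, $\len(A)=2^N$ if and only if $c=N$.
\end{theorem}

\begin{proof}
Write $A=Q/J$, where $(Q,\mathfrak n)$ is a regular local ring of dimension $c$ and $J\subseteq\mathfrak n^2$ is a parameter ideal. Then $\len(A)=e(J)\ge e(\mathfrak n^2)=2^c$. Theorem \ref{all} with $\fa=\mathfrak n$ gives $\len(A)\le(1+N/c)^c$. Comparing the two bounds shows that $N\ge c$.

For $y\ge1$ we have $1+y\le2^y$, with equality only at $y=1$. Taking $y=N/c$ gives the second inequality, which is strict when $N>c$. When $N=c$, the upper and lower bounds for $\len(A)$ both equal $2^N$.
\end{proof}

\begin{theorem}\label{watanabe}
Let $(R,\m)$ be a complete intersection of dimension $d\ge1$ with infinite residue field. Suppose that one of the following holds.
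\begin{enumerate}
\item $R$ is F-rational or pseudo-rational, and $N=d-1$.
\item $R$ is F-pure or Du Bois, and $N=d$.
\item $R$ is the local ring at a closed point of a complex variety with rational singularities, and $N=d-\lceil\lct(\m)\rceil$.
\end{enumerate}
Then $e(R)\le2^N$. Equality holds if and only if $R$ has embedding dimension $d+N$.
\end{theorem}

\begin{proof}
Let $J$ be a minimal reduction of $\m$. We claim that $\m^{N+1}\subseteq J$.

In case (1), we have $\m^d\subseteq\overline{J^d}\subseteq J$ by Theorem \ref{BS}. In case (2), we have $\overline{J^{d+1}}\subseteq J$ by \cite[Corollary B]{MMRS}; see also \cite{HW}. In case (3), the multiplier ideal $\cJ(\m^{\lceil\lct(\m)\rceil-1})$ is the unit ideal. Hence $\m^{N+1}\subseteq\cJ(\m^d)$, and $\cJ(\m^d)\subseteq J$ by Skoda's theorem \cite[\S4.1]{HS}.

The ring $R/J$ is an Artinian complete intersection of length $e(R)$. Its embedding dimension is that of $R$ minus $d$. If $R$ is regular, the assertions are clear. Otherwise they follow from Theorem \ref{artin}.
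\end{proof}

Case (1) is Watanabe's conjecture, and case (3) is Shibata's refinement of it for rational singularities. The bound $2^{d-1}$ is attained by the intersection of $d-1$ general quadrics in $2d-1$ variables.

\begin{remark}
Let $f\in\CC[[x_1,\dots,x_d]]$ have an isolated critical point, and let $J$ be its Jacobian ideal. The numbers $e_i(\m,J)$ are Teissier's sectional Milnor numbers $\mu^{(d-i)}$ \cite{Te}. So if $\m^{N+1}\subseteq J$, Theorem \ref{all} gives $N+d\ge\sum_{i=1}^d\mu^{(i)}/\mu^{(i-1)}$.
\end{remark}

\section{Equality in Regular Rings}

Our last theorem describes the ideals for which Theorem \ref{DP} is an equality. The case in which all the ratios $e_i/e_{i-1}$ agree is due to de Fernex, Ein and Musta\c t\u a \cite{dFEM}. The general statement is a conjecture of Bivi\`a-Ausina, who treated monomial ideals \cite{Bi}. Baily proved it for homogeneous ideals \cite{Ba}. The proof below examines the case of equality in Proposition \ref{count}, with the restriction theorem for multiplier ideals replacing Lemma \ref{roots}. We have not determined the case of equality for $\sigma(\fa,J)$ in singular rings or in positive characteristic.

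\begin{theorem}\label{equality}
Let $\fa$ be an $\m$-primary ideal of $R=\CC[[x_1,\dots,x_d]]$. Then $\lct(\fa)=\sigma(\fa,\m)$ if and only if there are a regular system of parameters $z_1,\dots,z_d$ and positive integers $a_1,\dots,a_d$ such that
\[
\overline\fa=\overline{(z_1^{a_1},\dots,z_d^{a_d})}.
\]
\end{theorem}

\begin{proof}
If $\fa$ has this form and $a_1\le\dots\le a_d$, then $e_j=a_1\cdots a_j$ and $\lct(\fa)=\sum1/a_i$. So equality holds.

For the converse, put $c=\lct(\fa)$ and assume that $c=\sigma(\fa,\m)$. After a general linear change of coordinates, $e(\fa R_j)=e_j$ for all $j$. Define the \emph{leading exponent} $u\in\NN^d$ of a nonzero $f\in R$ as follows. Let $u_d$ be the largest power of $x_d$ dividing $f$, divide by $x_d^{u_d}$, set $x_d=0$, and continue with $x_{d-1}$.

The curve $R_1=\CC[[x_1]]$ has one branch. The corresponding set $\Gamma$ of Section 3 consists of the points $u/n$, where $u$ is the leading exponent of some $f\in\fa^n$. Truncating $f$ in high degree, we may always take it to be a polynomial. The multiplier ideals below can thus be computed on $\CC^d$ near the origin.

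\begin{lemma}\label{restrict}
If $f$ has leading exponent $u$ and $s>0$ is rational, then $\cJ(f^s)$ contains an element with leading exponent $(\lfloor su_1\rfloor,\dots,\lfloor su_d\rfloor)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{restrict}]
Write $f=x_d^{u_d}g$, let $H=\{x_d=0\}$, and let $\theta$ be the fractional part of $su_d$. Then $\cJ(f^s)=x_d^{\lfloor su_d\rfloor}\cJ(x_d^\theta g^s)$. Since $\theta<1$, the restriction theorem \cite[\S9.5]{La} says that the image of $\cJ(x_d^\theta g^s)$ on $H$ contains $\cJ\big(H,(g|_H)^s\big)$. The lemma follows by induction on $d$.
\end{proof}

For $f\in\fa^n$ we have $\cJ(f^{t/n})\subseteq\cJ(\fa^t)$. The lemma therefore shows that, for rational $t>0$,
\begin{equation}\label{lead}
\cJ(\fa^t)\text{ contains an element with leading exponent }\lfloor t\gamma\rfloor\text{ for every }\gamma\in\Gamma.\tag{D}
\end{equation}
As $\cJ(\fa^c)\ne R$, no point of $\Gamma$ has all its coordinates less than $1/c$. Proposition \ref{count} applies with $t=c$ and produces numbers $a_1,\dots,a_d$. We are in the case of equality of Lemma \ref{numerical}, so $a_i=e_i/e_{i-1}$. In particular $\sum1/a_i=c$ and $e(\fa)=a_1\cdots a_d$.

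We next show that the closure $\overline\Gamma$ equals
\[
\Sigma=\Big\{\gamma\in\mathbb R^d_{\ge0}:\ \sum\gamma_i/a_i\ge1\Big\}.
\]
Proposition \ref{count}(2) gives $\overline\Gamma\subseteq\Sigma$. By \eqref{length}, $\len(R/\fa^n)$ is the number of points of $\NN^d$ which are not leading exponents of elements of $\fa^n$. The set $\overline\Gamma$ is stable under adding vectors in $\mathbb R^d_{\geq 0}$, so this number is at least $n^d$ times the volume of $\mathbb R^d_{\ge0}\setminus\overline\Gamma$. That volume is consequently at most $e(\fa)/d!$, which is the volume of $\mathbb R^d_{\ge0}\setminus\Sigma$. Hence $\overline\Gamma=\Sigma$.

Let $\varepsilon_i$ be the $i$th unit vector, and put $\mathbf 1=(1,\dots,1)$. Choose a rational number $t$ with $c\le t<c+1/a_i$ such that $\cJ(\fa^{t'})$ is constant for $t\le t'<c+1/a_i$. The point $(\mathbf 1+\varepsilon_i)/t$ lies in the interior of $\Sigma$. So some $\gamma\in\Gamma$ is strictly smaller in every coordinate, and $\lfloor t\gamma\rfloor$ is either $0$ or $\varepsilon_i$. The first possibility is excluded by \eqref{lead}, since $\cJ(\fa^t)\ne R$. Thus there is an element $z_i$ with leading exponent $\varepsilon_i$ such that
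\[
z_i\in\cJ(\fa^{t'})\quad\text{for all }t'<c+1/a_i .
\]
Modulo $(x_{i+1},\dots,x_d)$, the element $z_i$ is a unit times $x_i$. Therefore $z_1,\dots,z_d$ is a regular system of parameters.

Let $v$ be a divisorial valuation computing $\lct(\fa)$, scaled so that $v(\fa)=1$. Its log discrepancy is then $A(v)=c$. Every $z\in\cJ(\fa^{t'})$ satisfies $v(z)+A(v)>t'$, so $v(z_i)\ge1/a_i$. For any regular system of parameters one has $A(v)\ge\sum v(z_i)$, with equality only when $v$ is monomial in those parameters \cite[\S5]{JM}. Here
\[
c=A(v)\ \ge\ \sum v(z_i)\ \ge\ \sum1/a_i=c .
\]
It follows that $v$ is the monomial valuation with $v(z_i)=1/a_i$.

Choose $k$ so that every $ka_i$ is an integer, and put $\fb=(z_1^{ka_1},\dots,z_d^{ka_d})$. Since $v(\fa^k)=k$, we have $\fa^k\subseteq\overline\fb$. Both ideals have multiplicity $k^da_1\cdots a_d$, so $\overline{\fa^k}=\overline\fb$ by Rees's multiplicity theorem \cite[Theorem 11.3.1]{SH}. Restricting to the $z_i$-axis shows that $a_i$ is the order of $\fa$ along that axis, and so is an integer. We may therefore take $k=1$.
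\end{proof}

\end{document}
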